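\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cW{\mathcal{W}}
\def\bR{\mathbf{R}}
\def\bT{\mathbf{T}}

\begin{document}

\title[Optimal regularity of the free boundary]{Optimal regularity of free boundaries in\\ parabolic non-local obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularity of the free boundary near regular points in the parabolic obstacle problem for $(-\Delta)^s$, and for other stable operators with smooth kernels, for all $s\in(\frac12,1)$. For smooth obstacles the free boundary is $C^\infty$ in space and $C^{5/2}$ in time. The exponent $\frac52$ is optimal for every such operator and in every dimension, so smoothness in space-time is false in general.

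The loss of regularity is caused by singular points elsewhere: a bounded free boundary is $C^\infty$ in space-time near any time at which all its points are regular.
\end{abstract}

\maketitle

\section{Introduction}

The obstacle problem for the fractional Laplacian,
$$\min\{(-\Delta)^su,\,u-\varphi\}=0\quad\text{in }\R^n,$$
describes the optimal stopping of a stable process. Its regularity theory goes back to Silvestre \cite{S07} and to Caffarelli, Salsa and Silvestre \cite{CSS08}. The free boundary $\partial\{u>\varphi\}$ is $C^{1,\alpha}$ near its regular points \cite{CSS08}, and it is $C^\infty$ there when $\varphi$ is smooth \cite{JN17,KRS19}. These two results were extended to general stable operators in \cite{CRS17} and \cite{AR20}. A second proof of smoothness is given in \cite{BRW25}.

This paper concerns the evolution problem
\begin{equation}\label{eq:obst}
\begin{array}{rcll}
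\min\{(\partial_t+L)u,\,u-\varphi\}&=&0&\text{in }\R^n\times(0,T),\\
u(\cdot,0)&=&\varphi&\text{in }\R^n,
\end{array}
\end{equation}
for operators
\begin{equation}\label{eq:L}
\begin{gathered}
Lw(x)=p.v.\int_{\R^n}(w(x)-w(y))K(x-y)\,dy,\\
K\text{ even, homogeneous of degree }-n-2s,\qquad 0<\inf_{\S^{n-1}}K\le\sup_{\S^{n-1}}K<\infty.
\end{gathered}
\end{equation}
Caffarelli and Figalli \cite{CF13} proved that solutions are $C^{1+s}$ in space when $L=(-\Delta)^s$. For $s>\frac12$, Barrios, Figalli and Ros-Oton \cite{BFR18} showed that the free boundary is $C^{1,\alpha}$ in space-time near \emph{regular points}. These are the free boundary points $(x_0,t_0)$ at which $\sup_{Q_r(x_0,t_0)}(u-\varphi)$ is comparable to $r^{1+s}$. Figalli, Ros-Oton and Serra \cite{FRS23} extended this to all operators \eqref{eq:L} and treated $s=\frac12$. See \cite{RT21} for $s<\frac12$, and \cite{ACM26} for the continuity of $\partial_tu$ with time-dependent obstacles.

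To our knowledge, the best result on higher regularity is that of Kukuljan \cite{K22}. For $s>\frac12$, $K\in C^5(\S^{n-1})$ and $\varphi\in C^4$, he proved that near regular points the free boundary is $C^{2+\alpha}$ in the parabolic H\"older scale. His argument gives fewer than three derivatives in space and fewer than two in time, even for smooth data. He asked whether the free boundary is $C^\infty$ near regular points, at least in space.

We show that the answer is yes in space and no in time, and we find the exact regularity in time. Below, $C^{5/2}=C^{2,1/2}$ is the usual Euclidean H\"older space, and $C_b^\infty$ consists of the functions with bounded derivatives of all orders.

\begin{theorem}\label{thm:main}
Let $s\in(\frac12,1)$, let $L$ be as in \eqref{eq:L} with $K\in C^\infty(\S^{n-1})$, and let $\varphi\in C_b^\infty(\R^n)$. Let $u$ solve \eqref{eq:obst}. Then near any regular free boundary point, after a rotation in $x$, we have $\{u>\varphi\}=\{x_n>g(x',t)\}$, where
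$$D^j_{x'}g\in C^{5/2}\text{ in the variables }(x',t),\qquad\text{for every }j\ge0.$$
In particular, the free boundary is $C^\infty$ in space near regular points.
\end{theorem}

The exponent $\frac52$ does not depend on $s$, and it cannot be raised.

\begin{theorem}\label{thm:sharp}
Let $n\ge1$ and $T>0$, and let $s$ and $L$ be as in Theorem \ref{thm:main}. There are two obstacles in $C_b^\infty(\R^n)$, tending to zero at infinity, whose solutions have a common regular point $(x_0,t_0)$ with the following property. Their graphs $g$ and $\bar g$ near this point coincide for $t\le t_0$, and
$$\bar g(x_0',t_0+h)-g(x_0',t_0+h)\ge c\,h^{5/2}$$
for some $c>0$ and all small $h>0$. Hence one of the two free boundaries is not $C^{5/2+\eps}$ near $(x_0,t_0)$ for any $\eps>0$.
\end{theorem}

In this example a whole ball, away from $x_0$, leaves the contact set at time $t_0$. Some singular event of this kind is necessary.

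\begin{theorem}\label{thm:smooth}
In the setting of Theorem \ref{thm:main}, assume that the free boundary is bounded and that all its points at time $t_0\in(0,T)$ are regular. Then it is a $C^\infty$ hypersurface of $\R^n\times(t_0-\delta,t_0+\delta)$ for some $\delta>0$.
\end{theorem}

The free boundary is bounded, for instance, if $\varphi\ge0$ has compact support. We also treat data of finite smoothness. The case $\theta=4$ of the next result has exactly the hypotheses of \cite[Theorem 1.1]{K22}.

\begin{theorem}\label{thm:finite}
Let $s\in(\frac12,1)$ and let $\theta\ge4$ be an integer. Assume that $K\in C^{\theta+1}(\S^{n-1})$ and $\|\varphi\|_{C^\theta(\R^n)}<\infty$. Then, near regular points, $g\in C^{5/2}$ in $(x',t)$, and $g(\cdot,t)\in C^{\theta-s-\eps}$ uniformly in $t$ for every $\eps>0$.
\end{theorem}

The proofs in \cite{AR20,K22} rest on boundary Harnack inequalities of increasing order. In the parabolic case these are limited by the poor global regularity of $u$ in time. We use only the lowest order inequality of \cite{K22} and argue by approximation.

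Suppose that $g\in C^N$. Mollifying at scale $\sigma$ moves the graph by $\eta=\sigma^N$. On the new graph $u-\varphi$ is of size $\eta^{1+s}$, which is much smaller than $\eta$. Up to this error, $u-\varphi$ solves a linear Dirichlet problem in the mollified domain, and an energy estimate shows that such solutions are tangentially smooth at scale $\sigma$. Reading $g$ off from $u-\varphi$ at a suitable height then gives $g\in C^{N+\kappa}$, with $\kappa>0$ independent of $N$.

In the time direction the iteration is stopped by the non-local tail of $u$. We prove that tails are always $C^{1,1}$ in time, and that to leading order $g$ is a half-integral in time of the tail (Proposition \ref{prop:formula}). This explains the exponent $2+\frac12$.

\begin{remark}
Combining smoothing with a superlinear error is the idea behind the Nash--Moser method, which Schaeffer \cite{Sch75} applied to the classical obstacle problem. The deformation in Proposition \ref{prop:tangential} is a version of Angenent's parameter trick \cite{An90}. That rough tails limit time regularity is known for linear equations \cite{CD14,FR17}. We do not treat the cases $s\le\frac12$.
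\end{remark}

\subsection{Organisation of the paper}
Section \ref{sec:notation} fixes the notation and recalls the results of \cite{FRS23}. Section \ref{sec:linear} contains the linear estimates. Theorems \ref{thm:main}, \ref{thm:smooth} and \ref{thm:finite} are proved in Section \ref{sec:FB}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}. Two auxiliary proofs are left to the appendix.

\section{Notation and preliminary definitions}\label{sec:notation}

Throughout, $s\in(\frac12,1)$. Except in Section \ref{sec:finite}, $K$ and $\varphi$ are as in Theorem \ref{thm:main}. We write $x=(x',x_n)$, $z=(x',t)$, and $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^{2s},t_0+r^{2s})$. Constants never depend on the small parameters $h$ and $\sigma$ used below. The phrase ``near the origin'' refers to a neighbourhood independent of them.

The symbol $\cA(p)=\int(1-\cos(p\cdot y))K(y)\,dy$ of $L$ is positive and smooth for $p\ne0$. On functions of $\rho=p\cdot x$ the operator $L$ acts as $\cA(p)(-\partial_\rho^2)^s$. In particular, in $\{\rho>0\}$ we have the well-known identity
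\begin{equation}\label{eq:powers}
L\rho_+^{\nu}=c_\nu\cA(p)\rho^{\nu-2s},\qquad c_\nu>0\text{ if }0<\nu<s,\qquad c_\nu<0\text{ if }s<\nu<2s.
\end{equation}

We set $v=u-\varphi$, $f=-L\varphi$ and $\Omega=\{v>0\}$, and we denote the free boundary by $\Gamma=\partial\Omega\cap\{0<t<T\}$. Then $v$ is the bounded solution of
\begin{equation}\label{eq:v}
\min\{(\partial_t+L)v-f,\,v\}=0,\qquad v(\cdot,0)=0.
\end{equation}
The comparison principle for \eqref{eq:v} gives $0\le\partial_tv\le\|f\|_{L^\infty}$. We take the following from \cite[Theorem 1.1, Corollaries 1.4 and 1.7]{FRS23}.

\begin{theorem}[\cite{FRS23}]\label{thm:FRS}
Let $L$ be as in \eqref{eq:L} and $\|\varphi\|_{C^4(\R^n)}<\infty$. There is $\alpha\in(0,s)$ for which the following holds.
\begin{enumerate}
\item On $\R^n\times[t_1,t_2]$, with $0<t_1<t_2<T$, the function $v$ is $C^{1+s}$ in $x$ and $C^{1,\alpha}$ in $(x,t)$.
\item If $(x_0,t_0)\in\Gamma$ is not regular, then $\sup_{Q_r(x_0,t_0)}v\le C_\eps r^{2-\eps}$ for all $\eps>0$.
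\item The regular points form an open subset of $\Gamma$. Near each of them, after a rotation in $x$, we have $\Omega=\{x_n>g(z)\}$ with $g\in C^{1,\alpha}$.
\end{enumerate}
\end{theorem}

A \emph{chart} is a function $g\colon\cO\to\R$ as in (3), with $\cO\subset\R^n$ open, whose graph consists of regular points. In a chart we put
$$V(z,\rho)=v(x',g(z)+\rho,t).$$

\begin{definition}
Let $\xi$ be one of the tangential coordinate directions $e_1,\dots,e_{n-1},e_t$, and let $\delta_hw=w(\cdot+h\xi)-w$. For $N>0$, a bounded continuous function $w$ belongs to the Zygmund class $\Lambda^N_\xi$ if $|\delta_h^kw|\le Ch^N$ for some integer $k>N$ and all small $h>0$.
\end{definition}

We use the following classical facts, for which see \cite{Kr83}. The class does not depend on $k$. It is stable under products and under composition with smooth functions. If $N$ is not an integer, a function that is $\Lambda^N$ in each coordinate direction is locally $C^N$. Finally, let $\phi\in C_c^\infty(-1,1)$ have integral one and sufficiently many vanishing moments, and let $w_\sigma=\int w(\cdot-\sigma\tau\xi)\phi(\tau)\,d\tau$. Then, for $w\in\Lambda_\xi^N$,
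\begin{equation}\label{eq:moll}
|w-w_\sigma|\le C\sigma^N,\qquad|\partial_\xi^jw_\sigma|\le C_j\sigma^{-j}\|w\|_{L^\infty}.
\end{equation}

Let $\omega(x)=(1+|x|^2)^{-(n+2s)/2}$. Let $\cW$ be the Fr\'echet space of smooth functions $\psi$ on $\R^n$ with $|D^j\psi|\le C_j\,\omega$ for all $j$. Since $\omega*\omega\le C\omega$, we have $L\cW\subset\cW$.

\begin{definition}
Property $\bR(\xi,N)$ holds in a chart if, for every $z_0\in\cO$, we have $g\in\Lambda^N_\xi$ near $z_0$ and $V\in\Lambda_\xi^N$ near $(z_0,0)$.

Property $\bT(m)$ holds in an open interval $I$ if, for every $\psi\in\cW$, the function $t\mapsto\int\psi(x)v(x,t)\,dx$ is locally of class $\Lambda^m$ in $I$.
\end{definition}

By the uniform boundedness principle, the local bounds in $\bT(m)$ are uniform on bounded subsets of $\cW$.

\section{Boundary estimates in moving domains}\label{sec:linear}

In this section $\gamma=\gamma(z)$ is a function on $\R^n$ with $\|\nabla_z\gamma\|_{C^\alpha}\le M_0$. We study the linear equation in $\{x_n>\gamma\}$.

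\subsection{The Dirichlet problem}

We flatten the boundary with the volume preserving map
$$\Phi(y,t)=(\Phi_t(y),t)=(y',\,y_n+\gamma(y',t),\,t),$$
and we also write $(z,y_n)$ for $(y,t)$. Fix $r\in(0,1)$, and let
$$D=(-r,r)^{n-1}\times(0,r),\qquad \cD=D\times(-r,r).$$
Let $\cH$ be the space of functions in $H^s(\R^n)$ that vanish outside $D$. In the new variables $\partial_t+L$ becomes $\partial_t+A(t)$, where
\begin{align*}
\langle A(t)U,\psi\rangle={}&-\int\partial_t\gamma\;\partial_nU\,\psi\,dy\\
&+\frac12\iint(U(y)-U(\bar y))(\psi(y)-\psi(\bar y))K(\Phi_t(y)-\Phi_t(\bar y))\,dy\,d\bar y .
\end{align*}
The coefficient $\partial_t\gamma$ does not depend on $y_n$, and $s\ge\frac12$. Hence the first term is bounded on $\cH\times\cH$ by a constant times $\|\partial_t\gamma\|_{L^\infty}$, and it vanishes when $\psi=U$. The second term is bounded and coercive. By Lions' theorem \cite[Chapter 3]{LM72}, $\partial_t+A$ is an isomorphism from
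$$\mathbb X=\{U\in L^2(-r,r;\cH):\ \partial_tU\in\mathbb Y,\ U(\cdot,-r)=0\}\quad\text{onto}\quad\mathbb Y=L^2(-r,r;\cH').$$
The norm of its inverse depends on $\gamma$ only through $M_0$.

Given a bounded $F$ and a bounded Lipschitz $G$, we denote by $S(F,G)$ the unique function $U$ with $U-G\in\mathbb X$ and $(\partial_t+A)U=F$ in $\cD$. We call $U\circ\Phi^{-1}$ an \emph{energy solution}. Testing with $(\pm U-\|G\|_{L^\infty}-(t+r)\|F\|_{L^\infty})_+$ gives
\begin{equation}\label{eq:max}
\|S(F,G)\|_{L^\infty}\le\|G\|_{L^\infty}+2r\|F\|_{L^\infty}.
\end{equation}

The next estimate is a special case of Kukuljan's boundary Harnack inequality \cite[Corollary 3.5]{K22}. The reduction to that statement is given in the appendix.

\begin{proposition}[\cite{K22}]\label{prop:BH}
There is $\beta>0$, depending only on $s$ and $\alpha$, with the following property. Let $\gamma(0)=0$, and let $E\in L^\infty(\R^n\times(-1,1))$ satisfy
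$$\left\{\begin{array}{rcll}(\partial_t+L)E&=&F&\text{in }Q_1\cap\{x_n>\gamma\},\\E&=&0&\text{in }Q_1\cap\{x_n\le\gamma\}.\end{array}\right.$$
Assume that $E$ is either continuous in $Q_1$ or an energy solution. Then
$$\big\|E/(x_n-\gamma)^s\big\|_{C^\beta(Q_{1/2}\cap\{x_n>\gamma\})}\le C\big(\|E\|_{L^\infty}+\|F\|_{L^\infty}\big).$$
The constant $C$ depends only on $n,s,\alpha,M_0$ and the bounds for $K$ in \eqref{eq:L}.
\end{proposition}

From now on we fix such a $\beta$, with $\beta\le\min\{\alpha,2s-1,\frac12\}$.

Since $2s>1$, parabolic dilations of a cylinder of radius $R\le1$ to unit size do not increase $M_0$. So suppose that the equation holds in a cylinder of radius $R$ centred on the graph at $z$, with $|E|\le B$ and $|F|\le BR^{-2s}$. Then there is a number $q(z)$, the \emph{trace} of $E$, such that
\begin{equation}\label{eq:BHscaled}
|q(z)|\le CBR^{-s},\qquad|E\circ\Phi(z,y_n)-q(z)y_n^s|\le CB(y_n/R)^{s+\beta}\quad\text{for }y_n>0.
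\end{equation}

\subsection{Tangential regularity}

If the domain and the data are smooth at scale $\sigma$ in a tangential direction, then so is the solution.

\begin{proposition}\label{prop:tangential}
Let $\xi$ be a tangential direction and $\sigma\in(0,1)$. Assume that for all $j\ge0$
$$\|\partial_\xi^j\nabla_z\gamma\|_{L^\infty}+\|\partial_\xi^jF\|_{L^\infty}+\|\partial_\xi^jG\|_{W^{1,\infty}}\le C_j\sigma^{-j}.$$
Then for every $k$ there are $c,C>0$, independent of $\sigma$, such that $U=S(F,G)$ satisfies
$$\|\delta_h^kU\|_{L^2(\frac12\cD)}\le C(h/\sigma)^k\qquad\text{for }0<h\le c\sigma.$$
\end{proposition}

\begin{proof}
Let $y_\xi$ be the coordinate in the direction $\xi$. Fix $\zeta\in C_c^\infty(-r,r)$ with $\zeta=1$ on $[-\frac r2,\frac r2]$. For small $\lambda$, the map
$$\Psi_\lambda(y,t)=(y,t)+\lambda\zeta(y_\xi)\xi$$
is a diffeomorphism that preserves $\cD$. Its Jacobian is $J_\lambda=1+\lambda\zeta'(y_\xi)$. Put $U^\lambda=U\circ\Psi_\lambda$ and $G^\lambda=G\circ\Psi_\lambda$. Then $U^\lambda-G^\lambda\in\mathbb X$ and
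$$(\partial_t+A_\lambda)U^\lambda=F^\lambda\quad\text{in }\cD,$$
where $A_\lambda$ and $F^\lambda$ are as follows.

If $\xi=e_t$, then $A_\lambda(t)=J_\lambda A(t+\lambda\zeta(t))$ and $F^\lambda=J_\lambda F\circ\Psi_\lambda$. If $\xi=e_i$, we test the equation of $U$ with $(\psi/J_\lambda)\circ\Psi_\lambda^{-1}$. This gives $F^\lambda=F\circ\Psi_\lambda$ and
\begin{align*}
\langle A_\lambda U,\psi\rangle={}&-\int(\partial_t\gamma\circ\Psi_\lambda)\,\partial_nU\,\psi\,dy\\
&+\frac12\iint(U(y)-U(\bar y))\Big(\frac{\psi}{J_\lambda}(y)-\frac{\psi}{J_\lambda}(\bar y)\Big)K_\lambda(y,\bar y)J_\lambda(y)J_\lambda(\bar y)\,dy\,d\bar y.
\end{align*}
In both cases the kernel is $K_\lambda(y,\bar y)=K(\Theta_\lambda(y)-\Theta_\lambda(\bar y))$, where $\Theta_\lambda$ is the spatial component of $\Phi\circ\Psi_\lambda$ at time $t$.

The maps $\Theta_\lambda$ are uniformly bi-Lipschitz. Differentiation in $\lambda$ produces only $\xi$-derivatives of $\gamma$, so $\partial_\lambda^j\Theta_\lambda$ is Lipschitz in $y$ with constant $C\sigma^{-j}$. Since $|D^iK(y)|\le C_i|y|^{-n-2s-i}$, the chain rule gives
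\begin{equation}\label{eq:kernel}
|\partial_\lambda^jK_\lambda(y,\bar y)|\le C\sigma^{-j}|y-\bar y|^{-n-2s}.
\end{equation}
The $j$-th derivative in $\lambda$ of the drift coefficient is bounded by $C\sigma^{-j}$, and it is still independent of $y_n$. Therefore $\partial_\lambda^jA_\lambda$ has norm at most $C\sigma^{-j}$, both from $\cH$ to $\cH'$ and from $W^{1,\infty}$ to $\cH'$, uniformly in $t$. In the same way, $\|\partial_\lambda^jF^\lambda\|_{L^\infty}+\|\partial_\lambda^jG^\lambda\|_{W^{1,\infty}}\le C\sigma^{-j}$.

For $|\lambda|\le c\sigma$, a Neumann series shows that $\partial_t+A_\lambda\colon\mathbb X\to\mathbb Y$ has a uniformly bounded inverse. The inverse is smooth in $\lambda$, and its $j$-th derivative has norm at most $C\sigma^{-j}$. From
$$U^\lambda=G^\lambda+(\partial_t+A_\lambda)^{-1}\big(F^\lambda-(\partial_t+A_\lambda)G^\lambda\big)$$
we get $\|\partial_\lambda^kU^\lambda\|_{L^2(\cD)}\le C\sigma^{-k}$. In $\frac12\cD$ we have $U^\lambda=U(\cdot+\lambda\xi)$, and the claim follows.
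\end{proof}

\subsection{Right-hand sides that oscillate in time}

For compactly supported $F$ we define the half-integral in time
$$\cI F(x,t)=\int_0^\infty\tau^{-1/2}F(x,t-\tau)\,d\tau.$$
It arises from the following one-dimensional fact. Let $P(\rho,\tau)$ be the probability that the process generated by $-(-\partial_\rho^2)^s$, started at $\rho$, stays positive up to time $\tau$. It solves the fractional heat equation in $\{\rho>0\}$ with initial value $1$. It vanishes for $\rho\le0$, and it is nonincreasing in $\tau$. By scaling and \cite[Chapter VIII, Proposition 2]{B96}, there is $c_*>0$ such that
\begin{equation}\label{eq:survival}
P(\rho,\tau)\le C\rho^s\tau^{-1/2},\qquad\lim_{\rho\downarrow0}\rho^{-s}P(\rho,\tau)=c_*\tau^{-1/2}.
\end{equation}

\begin{proposition}\label{prop:osc}
Let $\sigma$ be small and $R=\sigma^{1/(2s)}$. Let $H\in C_c^1(\R^{n+1})$ satisfy
$$\|H(\cdot,t)\|_{C^2}\le\sigma,\qquad\|\partial_tH(\cdot,t)\|_{C^1}\le1\qquad\text{for all }t,$$
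and let $Z=S(\partial_tH\circ\Phi,0)$. Then $|Z|\le C\sigma$, and near the origin
\begin{equation}\label{eq:osc}
|Z|\le C\sigma^{1/2}y_n^s,\qquad|Z-q(z)y_n^s|\le C\sigma(y_n/R)^{s+\beta}\qquad\text{for }y_n>0,
\end{equation}
where $q$ is the trace.

Assume moreover that $\|\nabla_zg\|_{C^\alpha}\le M_0$ and $|g-\gamma|\le\sigma$. For $z_0=(x_0',t_0)$ near the origin, put $x_0=(x_0',g(z_0))$ and $p=(-\nabla_{x'}g(z_0),1)$. Then
\begin{equation}\label{eq:trace}
\big|q(x_0',t)-c_*\cA(p)^{-1/2}\,\cI(\partial_tH)(x_0,t)\big|\le C\sigma^{1/2+\beta^2/32}\qquad\text{for }|t-t_0|\le\sigma.
\end{equation}
\end{proposition}

\begin{proof}
We have $Z-H\circ\Phi=S(-LH\circ\Phi,-H\circ\Phi)$, so $|Z|\le C\sigma$ by \eqref{eq:max}. Since $R^{2s}=\sigma$, we may apply \eqref{eq:BHscaled} with $B=C\sigma$. This gives \eqref{eq:osc}.

For \eqref{eq:trace} we compare $Z$ with a solution in a half-space. Let
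$$Z_0(\rho,t)=\int_0^\infty P(\rho,\cA(p)\tau)\,\partial_tH(x_0,t-\tau)\,d\tau.$$
With $\rho=p\cdot(x-x_0)$, this is a continuous function that vanishes for $\rho\le0$. By Duhamel's formula it solves $(\partial_t+L)Z_0=\partial_tH(x_0,t)$ in $\{\rho>0\}$. Integrating by parts and using the monotonicity of $P$, we get $|Z_0|\le2\sigma$. Hence $Z_0$ also satisfies \eqref{eq:osc}, with $\rho$ in place of $y_n$. By \eqref{eq:survival}, the coefficient of $\rho^s$ is $q_0(t)=c_*\cA(p)^{-1/2}\cI(\partial_tH)(x_0,t)$.

Now rescale. Let $\tilde Z$ and $\tilde Z_0$ be the functions $\sigma^{-1}Z\circ\Phi^{-1}$ and $\sigma^{-1}Z_0$, evaluated at $(x_0+Rx,t_0+\sigma t)$. In these variables we write $\rho=p\cdot x$. Put $M=R^{-\beta/4}$. In $Q_M$, the vertical distance between the rescaled graph of $\gamma$ and the hyperplane $\{\rho=0\}$ is at most
$$CR^{-1}\big((MR)^{1+\beta}+(MR)^{2s}+\sigma\big)\le CM^2R^\beta=CR^{\beta/2}=:\delta.$$
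So $Y=\tilde Z-\tilde Z_0$ is bounded by $C$, is continuous in $\overline{Q_M}$, and satisfies
$$|(\partial_t+L)Y|\le CMR\ \text{ in }Q_M\cap\{\rho>\delta\},\qquad|Y|\le C\delta^s\ \text{ in }Q_M\cap\{\rho\le\delta\}.$$

Let $\zeta\ge0$ be a smooth function that vanishes in $Q_{1/2}$ and equals $1$ outside $Q_1$. By \eqref{eq:powers}, for large $C_1$ the function $\mathcal B=C_1\rho_+^{s/2}+\zeta$ satisfies $(\partial_t+L)\mathcal B\ge1$ in $Q_1\cap\{\rho>0\}$. Since $M^{1+2s}R\le1$, the comparison principle gives $|Y|\le C\delta^s+C\mathcal B(x/M,t/M^{2s})$ in $Q_M$. Hence $|Y|\le CR^{\beta s/8}$ in $Q_2$.

We evaluate this at $x=\rho e_n$ and $|t|\le1$, with $\rho=R^{\beta/16}$, and use the expansions \eqref{eq:osc} of both functions. The result is
$$\sigma^{-1/2}|q-q_0|\le C\big(\rho^\beta+\rho^{-s}R^{\beta s/8}\big)\le CR^{\beta^2/16}.$$
As $R\le\sigma^{1/2}$, this is \eqref{eq:trace}.
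\end{proof}

\section{Regularity of the free boundary in space and time}\label{sec:FB}

\subsection{The expansion and the tails}

We need two facts about $v$. The first is local.

\begin{lemma}\label{lem:expansion}
In every chart there is a positive function $a\in C^\beta_{\rm loc}(\cO)$ such that
$$V(z,\rho)=a(z)\rho_+^{1+s}+O(\rho_+^{1+s+\beta})\qquad\text{as }\rho\to0,$$
locally uniformly in $z\in\cO$.
\end{lemma}

\begin{proof}
The function $\partial_nv$ is bounded and continuous. It vanishes outside $\Omega$ and solves $(\partial_t+L)\partial_nv=\partial_nf$ in $\Omega$. By Proposition \ref{prop:BH}, $\partial_nv/(x_n-g)^s$ is $C^\beta$ up to the graph. Integration in $x_n$ gives the expansion, with $a\ge0$. If $a$ vanished at some point, then $v=O(r^{1+s+\beta})$ in the cylinders $Q_r$ centred there, and the point would not be regular.
\end{proof}

The second fact is global, and it holds whatever the singular set looks like.

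\begin{proposition}\label{prop:tails}
For $0<t<t+2h<T$ we have
$$\int_{\R^n}|v(x,t+2h)-2v(x,t+h)+v(x,t)|\,\omega(x)\,dx\le Ch^2.$$
In particular, $\bT(2)$ holds in $(0,T)$.
\end{proposition}

\begin{proof}
Let $\xi=e_t$ and $Y=\delta_hv$, so that $0\le Y\le Ch$. By Theorem \ref{thm:FRS}(1), the equation \eqref{eq:v} holds pointwise. We claim that $(\partial_t+L)Y\le0$ everywhere. Where $Y>0$, we have $v(x,t+h)>0$, so $v$ solves the equation at $(x,t+h)$, while it is a supersolution at $(x,t)$. Where $Y=0$, the function $Y$ has a global minimum, so $\partial_tY=0$ and $LY\le0$.

It follows that
$$\frac d{dt}\int Y\omega\le-\int Y\,L\omega\le Ch.$$
Integrating from $t$ to $t+h$ we get $\int\delta_h^2v\,\omega\le Ch^2$. On the other hand, $\delta_h^2v\ge-Ch^2$ pointwise by semiconvexity (Lemma \ref{lem:semiconvex}). The two bounds together give the result.
\end{proof}

\subsection{The improvement step}\label{sec:step}

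Fix a chart and a tangential direction $\xi$. Assume that $\bR(\xi,N)$ holds for some $N\ge1+\beta$. If $\xi=e_t$, assume also that $\bT(m)$ holds, for some $m\ge2$, in an interval containing the times of the chart. We fix a point of the graph and translate it to the origin.

\medskip\noindent\emph{Localisation.}
Let $\chi(x)$, $\chi_0(t)$ and $\chi_1(x,t)$ be smooth cut-off functions, with values in $[0,1]$, that equal $1$ near the origin. We take the supports of $\chi$ and $\chi_0$ small, and that of $\chi_1$ in the interior of $\{\chi\chi_0=1\}$. Put $w=\chi\chi_0v$ and
\begin{equation}\label{eq:F}
F(x,t)=\chi_1(x,t)\Big(f(x)+\int_{\R^n}(1-\chi(y))K(x-y)v(y,t)\,dy\Big).
\end{equation}
Then $(\partial_t+L)w=F$ in $\Omega$ near the origin. The kernels $y\mapsto(1-\chi(y))D^jK(x-y)$ form a bounded subset of $\cW$ for each $j$. So all $x$-derivatives of $F$ are bounded, and under $\bT(m)$ they belong to $\Lambda^m_{e_t}$.

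We modify $g$ away from the support of $w$, so that it becomes a compactly supported function in $C^{1,\alpha}\cap\Lambda_\xi^N(\R^n)$. Then
$$W(z,\rho)=w(x',g(z)+\rho,t)$$
is Lipschitz, belongs to $\Lambda_\xi^N(\R^{n+1})$, and equals $V$ near the origin. Moreover $|W|\le C\rho_+^{1+s}$.

\medskip\noindent\emph{The approximate domain.}
Fix $0<\eps\le\beta/(8N)$. For small $h>0$ let
$$\sigma=h^{1-\eps},\qquad\eta=\sigma^N,\qquad\ell=\eta h^{-\beta/2}.$$
Then $h^N\le\eta\le h^{N-\beta/8}$ and $\eta\ll\ell\le h$. By \eqref{eq:moll} we can choose $C_0$ so that
$$\gamma=g_\sigma+C_0\eta\qquad\text{satisfies}\qquad0\le e:=\gamma-g\le2C_0\eta.$$
The norm $\|\nabla_z\gamma\|_{C^\alpha}$ is bounded independently of $h$. We use the notation of Section \ref{sec:linear} for this $\gamma$, with $r$ small and fixed. Let $\hat w=w\circ\Phi$. Since $\gamma\ge g$, the equation for $w$ holds in $\Phi(\cD)$. Thus
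$$\hat w=S(F\circ\Phi,\hat w),\qquad\hat w(z,y_n)=W(z,y_n+e(z)).$$

Let $F^*=F$ if $\xi$ is a space direction, and $F^*=F_\sigma$ if $\xi=e_t$. Define
$$Z=S((F-F^*)\circ\Phi,0),$$
so that $Z=0$ for space directions. If $\xi=e_t$, then $F-F_\sigma=\partial_tH$, where
$$H(x,t)=\sigma\int F(x,t-\sigma\tau)\tilde\phi(\tau)\,d\tau,\qquad\tilde\phi(\tau)=\mathbf 1_{\{\tau>0\}}-\int_{-\infty}^\tau\phi .$$
The function $\tilde\phi$ is supported in $[-1,1]$, and its first moments vanish, including its integral. Hence $|D_x^jH|\le C\sigma^{m+1}$ and $|D_x^j\partial_tH|\le C\sigma^m$. Proposition \ref{prop:osc} therefore applies to a fixed multiple of $\sigma^{-m}H$. In particular,
\begin{equation}\label{eq:Z}
|Z|\le C\sigma^{m+1},\qquad\text{and}\qquad|Z|\le C\sigma^{m+1/2}y_n^s\ \text{ near the origin.}
\end{equation}

\begin{proposition}\label{prop:step}
Let $k$ be sufficiently large, depending on $N$ and $\eps$. Then, near the origin and for all small $h$,
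\begin{gather}
\big|(1+s)a(z)\,\delta_h^kg(z)+\ell^{-s}\delta_h^kZ(z,\ell)\big|\le Ch^{N+\beta/8},\label{eq:stepg}\\
|\delta_h^kW(z,\rho)|\le C\big(|\delta_h^kg(z)|+\|Z\|_{L^\infty}+h^{N+\beta/8}\big).\label{eq:stepW}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1.} We show that near the origin, for $y_n>0$,
\begin{equation}\label{eq:key}
|\delta_h^k(\hat w-Z)|\le C\big(\eta^{1+s}+\eta h^\beta y_n^s\big).
\end{equation}
Let $G_0(z,y_n)=\hat w(z,-|y_n|)$. This function is Lipschitz, agrees with $\hat w$ in $\{y_n\le0\}$, and is bounded by $C\eta^{1+s}$. By linearity, $\hat w-Z=U+E+E_0$, where
$$U=S(F^*\circ\Phi,W_\sigma),\qquad E=S(0,\hat w-W_\sigma-G_0),\qquad E_0=S(0,G_0).$$

First, \eqref{eq:max} gives $|E_0|\le C\eta^{1+s}$.

Next, the datum of $E$ vanishes in $\{y_n\le0\}$. It is bounded by $C\eta$, because $|\hat w-W|\le C\eta$ and $|W-W_\sigma|\le C\sigma^N$. So $|E|\le C\eta$. By Proposition \ref{prop:BH}, the $C^\beta$ norm of $E/y_n^s$ near the origin is at most $C\eta$. Hence $|\delta_h^kE|\le C\eta h^\beta y_n^s$.

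Finally we consider $U$. By \eqref{eq:moll} and the chain rule, the functions $\gamma$, $F^*\circ\Phi$ and $W_\sigma$ satisfy the hypotheses of Proposition \ref{prop:tangential}. Thus $\|\delta_h^kU\|_{L^2(\frac12\cD)}\le Ch^{\eps k}$. Since $W_\sigma=0$ in $\{y_n\le0\}$, Proposition \ref{prop:BH} also bounds $U$ in $C^\beta$ near the origin, uniformly in $h$. Interpolating between $L^2$ and $C^\beta$, we obtain
$$|\delta_h^kU|\le Ch^{\eps k\vartheta},\qquad\vartheta=\frac{2\beta}{2\beta+n+1}.$$
We take $k$ so large that $\eps k\vartheta\ge2N$. Then $|\delta_h^kU|\le C\eta^2$, and \eqref{eq:key} follows.

For this $k$ we also have $|\delta_h^k\gamma|\le C(h/\sigma)^k\le C\eta^2$. Therefore
\begin{equation}\label{eq:e}
\delta_h^ke=-\delta_h^kg+O(\eta^2).
\end{equation}

\emph{Step 2.} Let $z_j=z+jh\xi$, for $0\le j\le k$. We use Lemma \ref{lem:expansion}, together with $\ell\le h$ and $e\ll\ell$:
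\begin{align*}
\hat w(z_j,\ell)&=a(z)(\ell+e(z_j))^{1+s}+O(\ell^{1+s}h^\beta)\\
&=a(z)\ell^{1+s}+(1+s)a(z)\ell^se(z_j)+O(\ell^{s-1}\eta^2+\ell^{1+s}h^\beta).
\end{align*}
By the choice of $\ell$, both terms in the error equal $\ell^s\eta h^{\beta/2}$. We take the $k$-th difference and use \eqref{eq:e}, which gives
$$\ell^{-s}\delta_h^k\hat w(z,\ell)=-(1+s)a(z)\delta_h^kg(z)+O(\eta h^{\beta/2}).$$
At height $\ell$, the right-hand side of \eqref{eq:key} is $C\ell^s\eta(h^{\beta s/2}+h^\beta)$. So the left-hand side of \eqref{eq:stepg} is at most $C\eta h^{\beta/4}\le Ch^{N+\beta/8}$.

\emph{Step 3.} For $\rho\le0$ we have $W=0$, so let $\rho>0$. The functions $\hat w$ are bounded in $C^{1,\beta}$ uniformly in $h$, and $\eta\le h$. Hence
$$W(z_j,\rho)=\hat w(z_j,\rho-e(z_j))=\hat w(z_j,\rho)-e(z_j)\,\partial_n\hat w(z,\rho)+O(\eta h^\beta).$$
Taking the $k$-th difference and using \eqref{eq:key} and \eqref{eq:e}, we obtain \eqref{eq:stepW}.
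\end{proof}

The gain $\beta/8$ does not depend on $N$, so we can iterate.

\begin{corollary}\label{cor:iterate}
In every chart, $\bR(e_i,N)$ holds for all $N$ and all $i\le n-1$. The functions $g$ and $a$ are $C^\infty$ in $x'$, with bounds that are locally uniform in $\cO$.

If $\bT(m)$ holds for some $m\ge2$, then $\bR(e_t,N)$ holds for all $N<m+\frac12$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:FRS}, $\bR(\xi,1+\beta)$ holds for every $\xi$. In a space direction $Z=0$. Since $a>0$, Proposition \ref{prop:step}, applied at each point of the chart, shows that $\bR(\xi,N)$ implies $\bR(\xi,N+\beta/8)$. So $\bR(\xi,N)$ holds for all $N$. Lemma \ref{lem:expansion} then gives $|\delta_h^ka|\le C(h^N\rho^{-1-s}+\rho^\beta)$ for all small $\rho>0$. The choice $\rho=h^{N/3}$ shows that $a\in\Lambda_\xi^{N\beta/3}$, for every $N$.

Now let $\xi=e_t$. By \eqref{eq:Z} and Proposition \ref{prop:step},
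$$|\delta_h^kg|+|\delta_h^kW|\le C\big(h^{N+\beta/8}+h^{(1-\eps)(m+1/2)}\big).$$
Since $\eps$ may be taken arbitrarily small, $\bR(e_t,N)$ implies $\bR(e_t,N')$ whenever $N'\le N+\beta/8$ and $N'<m+\frac12$. Finitely many steps reach any exponent below $m+\frac12$.
\end{proof}

\subsection{The optimal regularity in time}

We now identify the part of $g$ that is not better than $C^{5/2}$.

\begin{proposition}\label{prop:formula}
Fix a point of a chart. Let $F$ be given by \eqref{eq:F}, with sufficiently small cut-offs centred at this point, and let $\xi=e_t$. There is $\kappa>0$ such that, for every large $k$, for $z=(x',t)$ near the point, and for small $h$,
\begin{equation}\label{eq:formula}
\delta_h^kg(z)=-b(z)\,(\delta_h^k\cI F)(x',g(z),t)+O(h^{5/2+\kappa}).
\end{equation}
Here
$$b=\frac{c_*}{(1+s)\,a\,\cA(-\nabla_{x'}g,1)^{1/2}}>0.$$
\end{proposition}

\begin{proof}
By Proposition \ref{prop:tails} and Corollary \ref{cor:iterate}, we may apply Proposition \ref{prop:step} with $m=2$ and $N=\frac52-\frac\beta{16}$. The error in \eqref{eq:stepg} is then $O(h^{5/2+\beta/16})$.

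Let $q$ be the trace of $Z$. We have $\ell/R\le\sigma^{1-1/(2s)}\le\sigma^{\beta/2}$, so \eqref{eq:osc} gives
$$\ell^{-s}\delta_h^kZ(z,\ell)=\delta_h^kq(z)+O(\sigma^{5/2+\beta^2/2}).$$
For small $h$ we have $kh\le\sigma$ and $|g-\gamma|\le\sigma$. So \eqref{eq:trace} gives
$$\delta_h^kq(z)=c_*\cA(-\nabla_{x'}g(z),1)^{-1/2}\big(\delta_h^k\cI(F-F_\sigma)\big)(x',g(z),t)+O(\sigma^{5/2+\beta^2/32}).$$
Moreover, $|\delta_h^k\cI F_\sigma|\le C(h/\sigma)^k\le Ch^{2N}$. We recall that $\sigma=h^{1-\eps}$, and we fix $\eps$ small enough. Then all errors are $O(h^{5/2+\kappa})$, with $\kappa=\beta^2/64$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:tails}, every $x$-derivative of $F$ belongs to $\Lambda^2_{e_t}$. The half-integral maps compactly supported $\Lambda^2$ functions into $\Lambda^{5/2}$; see \cite[Chapter XII]{Z02}. Hence $|D_x^j\delta_h^k\cI F|\le C_jh^{5/2}$.

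By Corollary \ref{cor:iterate}, $g$ and $b$ are smooth in $x'$, uniformly in $t$. So the main term in \eqref{eq:formula} is $O(h^{5/2})$, together with all its derivatives in $x'$. The remainder is $O(h^{5/2+\kappa})$. It is the difference of two functions whose $x'$-derivatives of all orders are bounded uniformly in $h$ and $t$. By interpolation in $x'$, each of its $x'$-derivatives is $O(h^{5/2})$.

We conclude that $D_{x'}^jg\in\Lambda_{e_t}^{5/2}$ locally, for every $j$. This function is also smooth in $x'$, uniformly in $t$. Therefore it is $C^{5/2}$ in $(x',t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The free boundary is bounded and its regular part is open. So there is an open interval $I\ni t_0$ in which all free boundary points are regular. We show that $\bT(m)$ in $I$ implies $\bT(m+\frac14)$ in $I$. Since $\bT(2)$ holds, $\bT(m)$ then holds for all $m$. By Corollary \ref{cor:iterate}, $g$ is $\Lambda^N$ in every variable for every $N$, and hence it is smooth.

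Fix $t_1\in I$ and $\psi\in\cW$. The slice $\Gamma_{t_1}\subset\R^n$ is compact. By Corollary \ref{cor:iterate}, we can find finitely many $\chi_j\in C_c^\infty(\R^n)$ with the following properties. Their sum is $1$ near $\Gamma_{t_1}$. For $t$ near $t_1$, each $\chi_j$ is supported in the region of a chart where $g$ and $V$ are $\Lambda_{e_t}^{m+1/4}$. Then
$$\int\chi_j\psi\,v\,dx=\iint(\chi_j\psi)(x',g(x',t)+\rho)\,V(x',t,\rho)\,dx'\,d\rho$$
is of class $\Lambda^{m+1/4}$ near $t_1$.

For $t$ near $t_1$, the slice $\Gamma_t$ does not meet the support of $1-\sum\chi_j$. So we can write $1-\sum\chi_j=\chi^++\chi^-$, with $\chi^\pm\in C_b^\infty$, in such a way that $v>0$ on the support of $\chi^+$ and $v=0$ on that of $\chi^-$, for all these $t$. The term with $\chi^-$ vanishes. For the other one, the equation gives
$$\frac d{dt}\int\chi^+\psi\,v=\int\chi^+\psi f-\int v\,L(\chi^+\psi).$$
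The right-hand side is $\Lambda^m$, because $L(\chi^+\psi)\in\cW$. Hence $\int\psi v$ is $\Lambda^{m+1/4}$ near $t_1$.
\end{proof}

\subsection{Data of finite smoothness}\label{sec:finite}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Propositions \ref{prop:BH}, \ref{prop:osc} and \ref{prop:tails} and Lemma \ref{lem:expansion} use only \eqref{eq:L} and $\varphi\in C^4$. We repeat Section \ref{sec:step} with $m=2$, this time regularising also the kernel and the obstacle.

Let $\varsigma=\sigma$ if $\xi$ is a space direction, and $\varsigma=\sigma^{1/(2s)}$ if $\xi=e_t$. By \cite[Theorem 1.1]{K22}, $\nabla_{x'}g$ is Lipschitz in $x'$ and $C^{1/(2s)}$ in $t$. Hence
$$|\partial_\xi^j\nabla_{x'}\gamma|+|\partial_\xi^j\gamma|\le C\varsigma\sigma^{-j}\qquad\text{for }j\ge1.$$
Mollifying $K$ on the sphere, we find an operator $L^\varsigma$ of the form \eqref{eq:L}, with uniform ellipticity bounds, whose kernel satisfies
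$$|K-K^\varsigma|\le C\varsigma^{\theta+1},\qquad|D^iK^\varsigma|\le C_i\varsigma^{-i}\qquad\text{on }\S^{n-1}.$$
Proposition \ref{prop:tangential} holds for $L^\varsigma$ with uniform constants. Indeed, $\partial_\lambda^j\Theta_\lambda$ now has Lipschitz constant $C\varsigma\sigma^{-j}$ for $j\ge1$. So in \eqref{eq:kernel} each derivative of $K^\varsigma$ comes with a compensating factor $\varsigma$.

Write the function \eqref{eq:F} as $\chi_1f+F'$. By Proposition \ref{prop:tails}, the $x$-derivatives of $F'$ up to order $\theta+1$ belong to $\Lambda^2_{e_t}$. Let $F''$ and $\varphi^\sigma$ be mollifications in $x$ of $F'$ and $\varphi$ at scale $\sigma$, with a kernel whose moments vanish to high order. Put
$$\tilde F=F''-\chi_1L^\varsigma\varphi^\sigma.$$
Then $|D_x^j\tilde F|\le C_j\sigma^{-j}$ for all $j$, and $D_x^j\tilde F$ is bounded in $\Lambda^2_{e_t}$ for $j\le2$. These are the only bounds on $F$ used in Propositions \ref{prop:step} and \ref{prop:formula}. Since $w$ and $\varphi$ are $C^{1+s}$ in $x$, in $\Phi(\cD)$ we have
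$$(\partial_t+L^\varsigma)w=\tilde F+L^\varsigma(\varphi^\sigma-\varphi)+O(\varsigma^{\theta+1}).$$

We use $L^\varsigma$ and $\tilde F$ in place of $L$ and $F$. The last two terms above add to the decomposition of $\hat w$ two functions $Z'$ and $Z''$ with zero data. The function $Z'-(\varphi^\sigma-\varphi)\circ\Phi$ solves the homogeneous equation, so $|Z'|\le C\sigma^\theta$. The right-hand side of $Z'$ is $O(\sigma^{\theta-2s})$. Applying \eqref{eq:BHscaled} to $Z'$ with $R=\sigma$, and to $Z''$ at a fixed scale, we get
$$|Z'|+|Z''|\le C\big(\sigma^{\theta-s}+\varsigma^{\theta+1}\big)y_n^s.$$
Thus \eqref{eq:stepg} and \eqref{eq:stepW} hold with the additional error $C(\sigma^{\theta-s}+\varsigma^{\theta+1})$.

In space directions this error is $O(\sigma^{\theta-s})$. The iteration then gives $\bR(e_i,N)$ for all $N<\theta-s$.

In the time direction the error is $O(\sigma^3+\sigma^{5/(2s)})$, which is $O(h^{5/2})$ for small $\eps$. So $\bR(e_t,N)$ holds for all $N<\frac52$. The proof of Proposition \ref{prop:formula} now gives
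$$|\delta_h^kg|\le C\|\delta_h^k\cI\tilde F\|_{L^\infty}+Ch^{5/2}\le Ch^{5/2}.$$
Since $\theta-s>\frac52$, we conclude that $g\in C^{5/2}$.
\end{proof}

\section{Optimality of the exponent}\label{sec:sharp}

We start from a solution that has a regular point. Then we change the right-hand side inside its contact set, in a way that is not felt before the time of that point.

\begin{lemma}\label{lem:regularpoint}
Let $\bar\varphi\in C_c^\infty(\R^n)$ be nonnegative and not identically zero, and let $\bar v$ be the corresponding solution of \eqref{eq:v}. Then $\bar v$ has a regular point $(x_0,t_0)$ such that $\partial_t\bar v(\cdot,t_0)\not\equiv0$.
\end{lemma}

\begin{proof}
The constant $\max\bar\varphi$ is a supersolution of \eqref{eq:obst}. So the maximum points of $\bar\varphi$ stay in the contact set for all times. On the other hand $\bar v\not\equiv0$, since $-L\bar\varphi>0$ outside the support of $\bar\varphi$. Hence $\partial_t\bar v$ and $\bar v$ are positive on some set $\overline{B_{r_1}(x_1)}\times\{t_1\}$.

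Fix $t_2\in(t_1,T)$, and consider the cones
$$\mathcal C_M=\{t_1\le t\le t_2,\ |x-x_1|\le\varrho_M(t)\},\qquad\varrho_M(t)=r_1+M(t-t_1).$$
They lie in $\{\bar v>0\}$ for small $M>0$, but not for large $M$. For the critical value of $M$, the interior of $\mathcal C_M$ lies in $\{\bar v>0\}$, and its lateral boundary contains a free boundary point $(x_0,t_0)$ with $t_0>t_1$.

Fix $\nu\in(s,1)$ and let $\psi=(\varrho_M(t)^2-|x-x_1|^2)_+^\nu$. Write $d=\varrho_M(t)-|x-x_1|$. Blowing up at scale $d$ and using \eqref{eq:powers}, we see that $L\psi\le-cd^{\nu-2s}$ for small $d>0$. Also $|\partial_t\psi|\le Cd^{\nu-1}$, which is of lower order because $2s>1$. So for large $C_1$ the function $e^{-C_1t}\psi$ is a subsolution in the interior of $\mathcal C_M$.

The function $\partial_t\bar v\ge0$ solves the homogeneous equation there. By comparison, $\partial_t\bar v\ge c\psi$ in $\mathcal C_M$. Integrating in time, we get $\bar v(x,t_0)\ge cd^{1+\nu}$ for small $d>0$. Since $1+\nu<2$, Theorem \ref{thm:FRS}(2) shows that $(x_0,t_0)$ is regular.
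\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\bar\varphi$, $\bar v$ and $(x_0,t_0)$ be as in Lemma \ref{lem:regularpoint}, and let $\bar f=-L\bar\varphi$. Near $(x_0,t_0)$ the contact set is the region below a continuous graph, and $\bar v$ is nondecreasing in time. So there are $\delta>0$ and a ball $B^*$, with $x_0\notin\overline{B^*}$, such that $\bar v=0$ in $B^*\times(0,t_0+\delta]$. In this set,
$$\mu(x,t):=(\partial_t+L)\bar v-\bar f=-\bar f(x)-\int\bar v(y,t)K(x-y)\,dy$$
is nonnegative, smooth in $x$, and nonincreasing in $t$.

\emph{The second obstacle.} Choose nonnegative $\zeta_1,\zeta_2\in C_c^\infty(B^*)$ with disjoint supports. We require that $\zeta_1\le1$, that $\zeta_1=1$ on some ball $B$, and that
$$f_1:=\zeta_1\,\mu(\cdot,t_0)-\zeta_2$$
has integral zero. Then $|\widehat{f_1}(p)|\le C|p|$. Since $2s-1<n$, the function $|p|^j\widehat{f_1}(p)/\cA(p)$ is integrable for every $j\ge0$. Let $\varphi_1$ be the inverse Fourier transform of $\widehat{f_1}/\cA$. The obstacle $\varphi=\bar\varphi-\varphi_1$ belongs to $C_b^\infty$ and tends to zero at infinity. It satisfies $f:=-L\varphi=\bar f+f_1$. Let $v$ be the corresponding solution of \eqref{eq:v}.

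\emph{Comparison of the solutions.} For $t\le t_0$ and $x\in B^*$ we have
$$(\partial_t+L)\bar v-f=\mu(x,t)-\zeta_1\mu(x,t_0)+\zeta_2\ge0,$$
while $f=\bar f$ outside $B^*$. So $\bar v$ solves the new problem up to time $t_0$, and $v=\bar v$ for $t\le t_0$. Up to time $t_0+\delta$ we have $f=\bar f$ on $\{\bar v>0\}$. Thus $\bar v$ is a subsolution of the new problem, and $v\ge\bar v$.

In $B\times(t_0,t_0+\delta)$, after decreasing $\delta$,
\begin{align*}
(\partial_t+L)(v-\bar v)&\ge\mu(x,t_0)-\mu(x,t)\\
&=\int(\bar v(y,t)-\bar v(y,t_0))K(x-y)\,dy\ge c(t-t_0).
\end{align*}
The last inequality holds because $\partial_t\bar v$ is continuous, nonnegative, and not identically zero at time $t_0$. Fix $\zeta\in C_c^\infty(B)$ with $\zeta\ge0$ and $\zeta\not\equiv0$. For small $c'>0$, the comparison principle in $B\times(t_0,t_0+\delta)$ gives
\begin{equation}\label{eq:gap}
v-\bar v\ge c'(t-t_0)^2\zeta(x).
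\end{equation}

\emph{Comparison of the free boundaries.} Since $v(\cdot,t_0)=\bar v(\cdot,t_0)$, Lemma \ref{lem:expansion} and Theorem \ref{thm:FRS}(2) show that $(x_0,t_0)$ is also a regular point of $v$. The two free boundaries agree for $t<t_0$. So they have the same tangent plane at $(x_0,t_0)$, and they are graphs $g$ and $\bar g$ in the same coordinates. For $t\le t_0$ we have $g=\bar g$, and the coefficients $b$ in \eqref{eq:formula} coincide.

Define $F$ and $\bar F$ by \eqref{eq:F}, using the same cut-offs, with $\chi=0$ on $B^*$. Then
$$F-\bar F=\chi_1\int(1-\chi(y))K(x-y)(v-\bar v)(y,t)\,dy.$$
This vanishes for $t\le t_0$. By \eqref{eq:gap}, it is at least $c(t-t_0)_+^2$ near $(x_0,t_0)$. Therefore $\cI(F-\bar F)=0$ for $t\le t_0$, and $\cI(F-\bar F)(x,t_0+h)\ge ch^{5/2}$ for $x$ near $x_0$.

We write \eqref{eq:formula} for both solutions at $z=(x_0',t_0-(k-1)h)$, and subtract. In the $k$-th differences only the term at time $t_0+h$ survives. So
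$$(\bar g-g)(x_0',t_0+h)=b(z)\,\cI(F-\bar F)(x_0',g(z),t_0+h)+O(h^{5/2+\kappa})\ge c\,h^{5/2}$$
for small $h$. If both $g$ and $\bar g$ were $C^{5/2+\eps}$ with $\eps\in(0,\frac12)$, their difference would be $O(h^{5/2+\eps})$, because it vanishes for $t\le t_0$. This is impossible.
\end{proof}

\appendix
\section{Technical tools and lemmas}

\begin{proof}[Proof of Proposition \ref{prop:BH}]
We use the following case of \cite[Corollary 3.5]{K22}. Let $\nu\in(0,s)$, and let $d$ be comparable to $(x_n-\gamma)_+$ in $Q_1$. Let $u_1,u_2$ be H\"older continuous in $Q_1$ and vanish below the graph there. Assume that $|u_i|\le1$ in $\R^n\times(-1,1)$, and that $|(\partial_t+L)u_i|\le d^{-\nu}$ and $u_2\ge c_0d^s$ above the graph in $Q_1$. Then $u_1/u_2$ is bounded in the parabolic H\"older space of order $s-\nu$ in $Q_{1/2}\cap\{x_n>\gamma\}$. The bound depends only on $n,s,\nu,c_0,M_0$ and the bounds for $K$.

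We take for $d$ a regularised distance to the graph \cite{Li85}, extended by zero below the graph and truncated far from it. It is $C^{1,\alpha}$ up to the graph, and $|D^2d|\le Cd^{\alpha-1}$. The quotient $d/(x_n-\gamma)$ is $C^\alpha$ and bounded below in $Q_1$. By \cite[Section 2]{RS17} we have $|Ld^s|\le Cd^{\alpha-s}$, and clearly $|\partial_td^s|\le Cd^{s-1}$. So a multiple of $d^s$ is an admissible $u_2$, with $\nu=\max\{s-\alpha,1-s\}<s$. This gives the estimate for any $\beta\le(s-\nu)/(2s)$, provided that $E$ is H\"older continuous.

It remains to check that $E$ is locally H\"older continuous in $Q_1$; no uniform bound is needed. Fix $\nu'\in(s-\frac12,s)$, so that $d^{\nu'}$ has locally finite energy. Blowing up at scale $d$ and using \eqref{eq:powers}, we get $(\partial_t+L)d^{\nu'}\ge cd^{\nu'-2s}$ for small $d>0$. Take a small cylinder centred on the graph. Let $\zeta\ge0$ be a smooth function that vanishes near its centre and equals $\|E\|_{L^\infty}$ outside it. For large $C$, the function $Cd^{\nu'}+\zeta$ is a barrier for $\pm E$ in the part of the cylinder above the graph. Hence $|E|\le Cd^{\nu'}$ locally. Together with the interior estimates \cite[Theorem 1.3]{FR17}, this gives local H\"older continuity.
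\end{proof}

Semiconvexity is known; see \cite[Lemma 2.1]{BFR18} and \cite[Section 2]{RT21}. We include a short proof in the time direction that needs no decay of the obstacle.

\begin{lemma}\label{lem:semiconvex}
Let $\|\varphi\|_{C^4(\R^n)}<\infty$. Then $v(x,t+2h)-2v(x,t+h)+v(x,t)\ge-Ch^2$ for $0\le t<t+2h<T$.
\end{lemma}

\begin{proof}
By the comparison principle, $v$ lies below every bounded nonnegative supersolution of $(\partial_t+L)w\ge f$. Since $f\in C^2$, one such supersolution is $\frac12(v(x+y,t)+v(x-y,t))+C|y|^2t$. Together with $0\le v\le Ct$, this gives
$$2v(x,t)-v(x+y,t)-v(x-y,t)\le Ct\min\{|y|^2,1\}.$$
Hence $Lv(\cdot,t)\le Ct$.

It follows that $v(x,t+h)-v(x,h)+Cht$ is also a nonnegative supersolution, so it lies above $v(x,t)$. At $t=h$ this is the claim at time zero.

Finally, $\frac12(v(x,t+2h)+v(x,t))+Ch^2$ is a nonnegative supersolution. By the previous step it lies above $v(x,t+h)$ at $t=0$. By comparison, it does so for all $t$.
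\end{proof}

\end{document}
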